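\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,booktabs,fullpage,algorithm}
\usepackage[noend]{algpseudocode}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\cG}{\mathcal G}
\newcommand{\mass}{\operatorname{mass}}
\newcommand{\ip}[1]{\langle #1\rangle}

\title{On Finding Randomly Planted Cliques Without Degree Assumptions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider Feige's model in which $cn$ uniformly random vertices of an arbitrary $n$-vertex graph are turned into a clique. We give a randomized polynomial-time algorithm that finds a clique of size $n^{1-o(1)}$ for every host graph and every $c\ge n^{-o(1)}$. The previous guarantee, due to Agrimonti, Bressan and d'Orsi, needs $c>1/\log n$ and a bound $(1-p)n$ on the maximum degree of the host, and is vacuous for $p\le n^{-1/2}$. Our result separates the model from the worst case unless $\mathsf{NP}\subseteq\mathsf{BPP}$. Under the degree bound, and for $cp\ge n^{-1/80}$, we deterministically find a clique of size $\Omega(cpn)$, improving on $(c/3)^{O(\log(2/p)/c)}n$. For constant $p$ we find a clique as large as the planted one.
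\end{abstract}

\section{Introduction}

A graph may contain a very large clique and still give an efficient algorithm almost no way of finding one. For every $\varepsilon>0$, it is $\mathsf{NP}$-hard to tell graphs with a clique on $n^{1-\varepsilon}$ vertices from graphs with no clique on $n^\varepsilon$ vertices \cite{Has,Zuc}. If a clique of size $cn$ exists for a small constant $c$, the known algorithms return one of size $n^{\Theta(c)}$ \cite{BH,AK}. Even when the vertices split into three cliques, a recent algorithm needs $O(n^{0.1537})$ cliques to cover them \cite{DKYY}.

Random instances are much easier. A clique planted in $G(n,\frac12)$ can be recovered once it has $\Omega(\sqrt n)$ vertices \cite{AKS}. Up to logarithmic factors, this remains true in the semi-random model of Feige and Kilian \cite{FK,BBKS}, where an adversary controls the graph outside the clique but the edges leaving the clique come from a random cut. David and Feige \cite{DF} handled colorings planted at random in adversarial expanders.

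Feige \cite{Fei} asked what can be done when the host graph is unrestricted and only the position of the clique is random. The first answer, and the best we know of, is due to Agrimonti, Bressan and d'Orsi \cite{ABD}. If the host has maximum degree $(1-p)n$, their deterministic near-linear-time algorithm returns a clique of size
\begin{equation}\label{eq:old}
\frac n5\Big(\frac c3\Big)^{2+\frac2c\log\frac2p},
\end{equation}
provided this quantity is at least logarithmic. The bound is at most $1$ when $c\le1/\log n$ or $p\le n^{-1/2}$. They leave open whether a degree assumption is necessary, and they construct hosts on which sorting by degree gives essentially no advantage.

We show that, up to a factor $n^{o(1)}$ in the size of the clique, no assumption is necessary.

\begin{table}[h]
\centering
\begin{tabular}{llll}
\toprule
Input & Regime & Output clique & Reference\\
\midrule
worst case & small constant $c$ & $n^{\Theta(c)}$ & \cite{BH,AK}\\
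random planting & $c=\omega(1/\log n)$ & $(c/3)^{O(\log(2/p)/c)}\,n$ & \cite{ABD}\\
random planting & $c\ge n^{-o(1)}$, any host & $n^{1-o(1)}$ & Theorem~\ref{thm:main}\\
random planting & $cp\ge n^{-1/80}$ & $cpn/6$ & Theorem~\ref{thm:dense}\\
random planting & $cp\ge n^{-1/80}$, $c\le\frac23$, constant $p$ & $cn$ & Theorem~\ref{thm:dense}\\
\bottomrule
\end{tabular}
\caption{Polynomial-time guarantees. The host has maximum degree $(1-p)n$.}
\end{table}

\subsection{Results}

\begin{definition}[Random planting \cite{Fei,ABD}]
Let $G$ be a graph on a set $V$ of $n$ vertices, and let $cn\le n$ be a positive integer. To sample $\hat G\sim\cG(G,K_{cn})$, choose a uniformly random set $K\subseteq V$ of size $cn$ and add to $G$ all missing edges inside $K$.
\end{definition}

\begin{theorem}[Simplified version]\label{thm:main}
There is a randomized polynomial-time algorithm with the following guarantee. For every $c=c(n)\ge n^{-o(1)}$ and every $n$-vertex graph $G$, on input $\hat G\sim\cG(G,K_{cn})$ it returns a clique of size $n^{1-o(1)}$ with probability $1-o(1)$.
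\end{theorem}

The formal version, Theorem~\ref{thm:main-formal}, says that for every $\delta>0$ there is an $\varepsilon>0$ such that planting $n^{1-\varepsilon}$ vertices lets us find a clique of size $n^{1-\delta}$. By \cite{Has,Zuc}, such a guarantee is impossible in the worst case unless $\mathsf{NP}\subseteq\mathsf{BPP}$. The separation in \cite{ABD} is based on the Unique Games Conjecture.

Under the degree hypothesis of \cite{ABD} we can say more.

\begin{theorem}[Simplified version]\label{thm:dense}
Let $G$ have maximum degree $(1-p)n$, let $cp\ge n^{-1/80}$, and let $\hat G\sim\cG(G,K_{cn})$. With probability $1-o(1)$, a deterministic polynomial-time algorithm finds a clique of size at least $cpn/6$ in $\hat G$. If $c\le2/3$, then in time $n^{O(\log(2/p)/p)}$ it also produces a list of cliques that contains $K$.
\end{theorem}

For large $n$, the two theorems together beat \eqref{eq:old} wherever that bound is nontrivial. Indeed, \eqref{eq:old} is at most $c^2p^3n/360$, and we may assume $c>1/\log n$. If $p\ge n^{-1/100}$, then Theorem~\ref{thm:dense} gives $cpn/6$. Otherwise \eqref{eq:old} is below $n^{0.97}$, and Theorem~\ref{thm:main} gives $n^{1-o(1)}$.

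Our algorithms solve polynomially many linear programs, so they are slower than that of \cite{ABD}, and the $o(1)$ in the exponent decays very slowly. Whether one can reach size $\Omega(n)$ for constant $c$ and every host remains open.

\section{Techniques}

This section is informal. Let $F$ be the complement of $G$, so that planting deletes the edges of $F$ inside $K$ and our goal is an independent set.

\paragraph{Recovering a missing twin.}
Each vertex $v$ has two possible versions, one in $K$ and one outside, and we observe only one of these twins. If we could compare short walks started at the two twins, the difference between their endpoint distributions would reveal $K$.

To simulate the comparison, guess $u,v\in K$ that were adjacent in $F$. The surviving neighbors of $u$ are all outside $K$, and they are a random sample of a set that contains $v$. If the walks from this set have low effective dimension, then the walk from the missing twin of $v$ is nearly a linear combination of walks that we can see. A linear program exploits this without computing the combination. When $F$ has large minimum degree, walks of length two suffice, and Theorem~\ref{thm:dense} follows.

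\paragraph{Spreading the walks.}
A sparse $F$ may have structure at many scales, and a locally decoded set is useful only if its neighborhood is small. We therefore reweight the walks repeatedly, each time making them polynomially more spread out. After a constant number of rounds no further spreading is possible. At that point a typical walk stays in a region that has both low effective dimension and a small neighborhood.

\paragraph{Planting two more sets.}
The weights are computed from the input, so they depend on $K$ in a way that we cannot calculate. We plant two further random sets $K'$ and $K''$ ourselves, and compute the weights without regard to which of the three sets is which. By symmetry, a twin in $K$ and a twin in $K'$ then differ with a known sign pattern. The set $K''$ supplies the right-hand sides of the linear program.

\paragraph{Related ideas.}
Guessing a few clique vertices is standard \cite{AKS}. Collecting independent sets with small neighborhoods is Blum's notion of progress \cite{Blu}. The alternative between spreading and low rank is in the spirit of Arora, Barak and Steurer \cite{ABS}, and our arc weights come from a coarse version of parallel packing \cite{LN}. Lemma~\ref{lem:extra} is an argument with ridge leverage scores \cite{AM}. Calibrating against exchangeable artificial copies is reminiscent of knockoffs \cite{BC}.

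\section{Preliminaries}

We write $F$ and $\hat F$ for the complements of $G$ and $\hat G$, and $x\in\{0,1\}^V$ for the indicator of $K$. We write $N(S)$ for the neighborhood of $S$, and $N[S]=S\cup N(S)$. Logarithms $\log$ are binary, and $n$ is sufficiently large.

If $c>2/3$, removing a maximal matching from $\hat F$ leaves an independent set of size at least $(2c-1)n\ge cn/2$. So we assume $c\le2/3$. We may also assume that $c$ is known, by trying all $n$ values.

We estimate probabilities as if the $x_v$ were independent Bernoulli variables of mean $c$. The event $|K|=cn$ then has probability at least $1/(n+1)$, so conditioning on it multiplies failure probabilities by at most $n+1$.

The algorithms are written with real numbers. Their kernels come from a constant number of rounds of sums, products, quotients, minima and square roots of nonnegative numbers. Thus $O(\log n)$ significant bits give relative error $n^{-10}$, which affects none of our estimates.

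The next lemma says that a vector nearly orthogonal to a random part of a smooth family is nearly orthogonal to most members of the family. The exceptional members are fixed in advance.

\begin{lemma}[Extrapolation Lemma]\label{lem:extra}
Let $b_w=Uh_w$ for $w$ in a finite set $T$, where $U$ is a linear map between Euclidean spaces with Frobenius norm $\|U\|_F\le1$, and $\|h_w\|\le1$. Let $\zeta,q,\rho\in(0,1)$ satisfy $\zeta\rho\sqrt{|T|}\ge2$. There is a set $T_0\subseteq T$ with $|T_0|\le q|T|$ and the following property. If $T'$ contains each element of $T$ independently with probability $\rho$, then with probability at least $1-\exp(-\zeta^2\rho^2|T|/2)$, all $v\in T\setminus T_0$ and all vectors $e$ satisfy
\[
\ip{b_v,e}^2\le\frac1{q\sqrt\zeta}\Big(\zeta\|e\|^2+\frac1\rho\max_{w\in T'}\ip{b_w,e}^2\Big).
\]
\end{lemma}

\begin{proof}
Let $H$ have columns $h_w/\sqrt{|T|}$, and let $\Sigma=(UH)(UH)^\top=\frac1{|T|}\sum_wb_wb_w^\top$. The singular values $s_i$ of $UH$ sum to at most $\|U\|_F\|H\|_F\le1$. Hence the average of $\ell_v=b_v^\top(\Sigma+\zeta I)^{-1}b_v$ over $v\in T$ is
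\[
\sum_i\frac{s_i^2}{s_i^2+\zeta}\le\frac1{2\sqrt\zeta}.
\]
Let $T_0=\{v:\ell_v>1/(2q\sqrt\zeta)\}$, so that $|T_0|\le q|T|$.

Put $\Sigma'=\frac1{\rho|T|}\sum_{w\in T'}b_wb_w^\top$. Since $\|b_w\|\le1$, the variable $\|\Sigma'-\Sigma\|_F$ has second moment at most $1/(\rho|T|)$, and so mean at most $\zeta/2$. Adding or removing one element of $T'$ changes it by at most $1/(\rho|T|)$. By Lemma~\ref{lem:mcd} it is at most $\zeta$ with the stated probability. In that case, Cauchy--Schwarz gives
\[
\ip{b_v,e}^2\le\ell_v\,e^\top(\Sigma+\zeta I)e\le\ell_v\big(2\zeta\|e\|^2+e^\top\Sigma'e\big),
\]
which implies the claim.
\end{proof}

\section{Spreading walks and closed regions}\label{sec:spread}

This section is deterministic. Fix $\delta\in(0,1)$ and set
\[
\kappa=n^{\delta/4},\qquad\Lambda=\kappa^{1/24},\qquad h=\lceil192/\delta\rceil,\qquad
\theta_i=\kappa^{-1}\Lambda^{-i/2},\qquad\sigma_i=\beta^{-4\cdot30^i},
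\]
where $\beta$ is defined by $\sigma_h=1/\Lambda$. Thus $\beta$ is a small fixed power of $n$, and $J=\lceil2\log n/\log\beta\rceil$ depends only on $\delta$. When a level $i<h$ is understood, we write $\theta=\theta_i$, $\sigma=\sigma_i$ and $\tau=\sigma^{13}$. Note that
\begin{equation}\label{eq:params}
\beta\le\sigma^{-1/4}\qquad\text{and}\qquad\sigma^{30}=\sigma_{i+1}\ge1/\Lambda.
\end{equation}

Consider a graph on a vertex set $V$ with positive vertex weights $\pi$ that sum to $n$. A \emph{kernel} is a nonnegative function on $V\times V$. All sums are weighted by $\pi$:
\[
(MN)(u,v)=\sum_wM(u,w)\pi(w)N(w,v),\qquad M(u,S)=\sum_{v\in S}M(u,v)\pi(v),
\]
and $M(S,v)$ is defined in the same way. Let $\mass(M)=\frac1n\sum_u\pi(u)M(u,V)$. By Cauchy--Schwarz, $\mass(MM^\top)\ge\mass(M)^2$.

\begin{definition}[Flat kernel]
A kernel $M$ is \emph{$\theta$-flat} if its entries are at most $\theta$ and all sums $M(u,V)$ and $M(V,v)$ are at most $1$.
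\end{definition}

Multiplying a $\theta$-flat kernel on either side by any flat kernel preserves $\theta$-flatness. At level $i$ we use the damping functions
\[
\varphi(t)=\min\big\{1,\sqrt{\theta/(\Lambda t)}\big\},\qquad\Phi(t)=t\,\varphi(t),
\]
with $\varphi(0)=1$, and we apply them to kernels entrywise. If $M$ is $\theta_i$-flat, then $\Phi(M)$ is $\theta_{i+1}$-flat.

Given a $\theta$-flat kernel $Z$, the procedure $\textsc{Fill}(Z)$ assigns weights to the arcs, that is, to the ordered pairs of adjacent vertices. It starts with $P_0=n^{-2}$ on every arc, and for $0\le j<J$ it sets
\begin{align}
f_j(u,v)&=\sum_wZ(v,w)\,\pi(w)\,\varphi\big((P_jZ)(u,w)\big),\notag\\
P_{j+1}(u,v)&=P_j(u,v)\cdot\min\Big\{\beta,\ \frac1{P_j(u,V)},\ \frac1{P_j(V,v)},\ \frac1{\kappa P_j(u,v)},\ 1+\frac\beta\tau f_j(u,v)\Big\}.\label{eq:fill}
\end{align}
Pairs that are not arcs have weight $0$. The output is $P=P_J$, and we define $f_J$ by the same formula. The \emph{initial run} has no input $Z$ and omits the last term of the minimum. In both cases, let
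\[
B=\{u:P(u,V)>1/\beta\text{ or }P(V,u)>1/\beta\}.
\]

\begin{lemma}\label{lem:fill}
Every $P_j$ is $(1/\kappa)$-flat, and $\pi(B)\le2\beta n\mass(P)$. Moreover:
\begin{enumerate}
\item[(i)] Every arc $(u,v)$ with $u,v\notin B$ has $P(u,v)>1/(\kappa\beta)$ or $f_J(u,v)<\tau$. In the initial run the first alternative holds.
\item[(ii)] For $\textsc{Fill}(Z)$, we have $\mass(P)\le\frac1n+\frac{J\beta}\tau\mass(\Phi(PZ))$.
\end{enumerate}
\end{lemma}

\begin{proof}
The three middle terms in \eqref{eq:fill} preserve flatness, and so every multiplier is at least $1$. Hence $P_j$ is nondecreasing and $f_j$ is nonincreasing in $j$. The bound on $\pi(B)$ is Markov's inequality.

Since $n^{-2}\beta^J\ge1>1/\kappa$, every arc has a round in which its multiplier is less than $\beta$. Monotonicity now gives (i).

For (ii), note that $\mass(P_0)\le1/n$ and $\sum_vP_j(u,v)\pi(v)f_j(u,v)=\Phi(P_jZ)(u,V)$. Thus round $j$ adds mass at most $\frac\beta\tau\mass(\Phi(P_jZ))$. This is at most $\frac\beta\tau\mass(\Phi(PZ))$ because $\Phi$ is increasing.
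\end{proof}

\begin{algorithm}[h]
\caption{\textsc{Spread}}
\begin{algorithmic}[1]
\State $P\gets$ output of the initial run of \textsc{Fill}
\If{$\mass(P)<\beta^{-2}$} \textbf{stop early} \EndIf
\State $X_0\gets PP^\top$
\For{$i=0,1,2,\dots$}
\State $Z\gets(X_iX_i^\top)^2$,\quad $W\gets Z^2$,\quad $P\gets\textsc{Fill}(Z)$
\If{one of $\Phi(W)$ and $\Phi(PZ)$ has mass at least $\sigma_{i+1}$}
\State $X_{i+1}\gets$ the first such kernel
\Else\ \Return $Z,W,P,B$
\EndIf
\EndFor
\end{algorithmic}
\end{algorithm}

By induction, $X_i$ is $\theta_i$-flat and has mass at least $\sigma_i$. A $\theta_h$-flat kernel has mass at most $n\theta_h\le1/\kappa<\sigma_h$, so \textsc{Spread} ends before level $h$. At each level, $Z$ and $W$ are symmetric and $\theta$-flat, and $\mass(Z)\ge\sigma^4$.

Now suppose that $\pi\equiv1$ and that \textsc{Spread} does not stop early. For the returned kernels and each \emph{center} $o\in V$, define
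\begin{gather*}
C_o=\{w:W(o,w)\ge\theta/\Lambda\},\\
R_o=\{v\notin B:Z(v,C_o)\ge2\tau\},\qquad S_o=\{v:Z(o,C_v)\ge Z(o,V)/2\}.
\end{gather*}
We will search for an independent set inside $R_o\cap S_o$. Membership in $R_o$ keeps its neighborhood small, and membership in $S_o$ makes decoding possible.

\begin{lemma}[Closure Lemma]\label{lem:closure}\
\begin{enumerate}
\item[(i)] Every $o$ satisfies $|N[R_o]\setminus B|\le3\kappa\Lambda^3/\theta$.
\item[(ii)] Among the centers with $Z(o,V)\ge\sigma^5$, all but $\sigma^5n$ satisfy $Z\big(o,V\setminus(R_o\cap S_o)\big)\le\sigma^7$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Flatness gives $|C_o|\le\Lambda/\theta$ and $|R_o|\le|C_o|/(2\tau)\le\Lambda^2/\theta$. Consider the arcs $(u,v)$ with $u\notin B$ and $v\in R_o$. For each $v$, at most $\kappa\beta$ of them have $P(u,v)>1/(\kappa\beta)$. These account for at most $\kappa\Lambda^3/\theta$ vertices $u$.

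Every other such arc has $f_J(u,v)<\tau$, by Lemma~\ref{lem:fill}. Let $H_u=\{w:(PZ)(u,w)>\theta/\Lambda\}$. Then $Z(v,V\setminus H_u)\le f_J(u,v)<\tau$. It follows that $Z(v,C_o\cap H_u)>\tau$, and so $|C_o\cap H_u|>\tau/\theta$. Each $w$ lies in at most $\Lambda/\theta$ of the sets $H_u$. The number of these vertices $u$ is therefore at most $|C_o|\cdot(\Lambda/\theta)\cdot(\theta/\tau)\le\Lambda^3/\theta$.

(ii) Both $\Phi(W)$ and $\Phi(PZ)$ have mass less than $\sigma^{30}$. By Lemma~\ref{lem:fill} and \eqref{eq:params}, $|B|\le\sigma^{16}n$. Let $L$ be the sum of the entries of $W$ that are smaller than $\theta/\Lambda$. These entries are not damped, so $L\le\sigma^{30}n$. Expanding $W=Z^2$ in two ways gives
\[
L=\sum_{o,v}Z(o,v)\,Z(v,V\setminus C_o)=\sum_{o,v}Z(o,v)\,Z(o,V\setminus C_v).
\]
If $v\notin R_o$, then $v\in B$, or $Z(v,V)<4\tau$, or $Z(v,V\setminus C_o)>2\tau$. Hence
\[
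\sum_oZ(o,V\setminus R_o)\le|B|+4\tau n+\frac L{2\tau}\le5\sigma^{13}n.
\]
If $Z(o,V)\ge\sigma^5$ and $v\notin S_o$, then $Z(o,V\setminus C_v)>\sigma^5/2$. So the sum of $Z(o,V\setminus S_o)$ over these centers is at most $2L/\sigma^5\le\sigma^{13}n$. By Markov's inequality, at most $6\sigma^6n\le\sigma^5n$ of them violate the claim.
\end{proof}

\section{The twin graph}\label{sec:twin}

In this section and the next, $a\lesssim b$ means $a\le c^{-C}b$ for some $C$ that depends only on $\delta$. Since $c\le2/3$, this notation absorbs constants. We use it a bounded number of times. We can therefore choose $\varepsilon=\varepsilon(\delta)>0$ so that, for $c\ge n^{-\varepsilon}$, every hidden factor is at most $\beta$.

The algorithm samples sets $K'$ and $K''$ by including each vertex in each set independently with probability $c$. Let $x'$ and $x''$ be their indicators. The \emph{label} of $v$ is $\xi_v=(x_v,x'_v,x''_v)$. Labels are independent, and label $a\in\{0,1\}^3$ has probability $\nu(a)\gtrsim1$. Let $V_a$ be the set of vertices with label $a$.

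The \emph{observed graph} is $\hat F$ with the edges inside $K'$ and inside $K''$ deleted, and with unit vertex weights. We run \textsc{Spread} on it, and write $Z$, $W$ and so on for the resulting kernels.

\begin{definition}[Twin graph]
The twin graph has vertex set $\Omega=V\times\{0,1\}^3$ and weights $\bar\pi(v,a)=\nu(a)$. Vertices $(u,a)$ and $(v,b)$ are adjacent if $uv\in E(F)$ and no coordinate equals $1$ in both $a$ and $b$. We say that $(v,a)$ \emph{lies over} $v$.
\end{definition}

We identify $v\in V$ with the \emph{observed point} $(v,\xi_v)$. The observed graph is then an induced subgraph of the twin graph.

For the analysis, we also run \textsc{Spread} on the twin graph. This run ignores its own mass tests and copies the choices of the observed run, including the level at which it ends. Its kernels carry a bar, and they satisfy the same flatness bounds. There are at most $2^h$ sequences of choices. We call an object \emph{fixed} if it is determined by $F$, $c$ and such a sequence, and we include all the sequences in our union bounds.

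Permuting the three label coordinates is an automorphism of the weighted twin graph. Hence every twin kernel is invariant under these permutations. For $u,v\in V$ and $s,t\in\{0,1\}$, define
\begin{align*}
M^{\max}(u,v)&=\max_{a,b}M\big((u,a),(v,b)\big),\\
M^\Delta_{st}(u,v)&=M\big((u,10s),(v,10t)\big)-M\big((u,10s),(v,01t)\big).
\end{align*}
A nonnegative function of one or two points of $\Omega$ is \emph{tame} if changing their labels changes its value by a factor $\lesssim1$.

\begin{lemma}[Sign Lemma]\label{lem:sign}
The kernel $\bar Z$ is tame. Moreover, $\bar W^\Delta_{st}\ge0$ for all $s,t$, and $\bar W^\Delta_{00}\gtrsim\bar W^{\max}$ entrywise.
\end{lemma}

\begin{proof}
Say that arc weights $P$ are \emph{arc-tame} if the tameness condition holds among adjacent pairs. Suppose that $P$ is arc-tame and $M$ is tame. Then $P(u,\Omega)$, $P(\Omega,v)$, $PM$ and $PP^\top$ are tame. Indeed, the summed vertex can always be given the label $000$, which is compatible with every label and has weight $\gtrsim1$. Tameness is also preserved by sums, products, minima, reciprocals, $\varphi$ and $\Phi$. By induction over the boundedly many steps of \textsc{Spread}, all arc weights are arc-tame, and all the kernels $\bar X_i,\bar Z,\bar W$ are tame.

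Call an invariant kernel $M$ \emph{polarized} if, for some sign $\eta\in\{\pm1\}$, all $\eta M^\Delta_{st}$ are nonnegative and $\eta M^\Delta_{00}\gtrsim M^{\max}$. Arc weights are polarized with sign $-1$, because the first term of $M^\Delta_{st}$ vanishes and the second is controlled by arc-tameness. By invariance, transposition preserves polarization and its sign.

For a product, invariance under swapping the first two coordinates gives
\[
(MN)^\Delta_{st}(u,v)=\sum_{w\in V}\ \sum_{r\in\{0,1\}}\nu(10r)\,M^\Delta_{sr}(u,w)\,N^\Delta_{rt}(w,v).
\]
Here intermediate labels whose first two coordinates agree contribute zero, and the labels $10r$ and $01r$ have been paired. Also $(MN)^{\max}(u,v)\le\sum_wM^{\max}(u,w)N^{\max}(w,v)$. Keeping only the terms with $r=0$, we see that products of polarized kernels are polarized, and that their signs multiply.

Finally, $\Phi$ is increasing and concave, and its one-sided derivatives at $t$ are at least $\Phi(t)/(2t)$. For $0\le t_1\le t_2\le t_3$ with $t_3>0$, this gives
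\[
\Phi(t_2)-\Phi(t_1)\ge(t_2-t_1)\frac{\Phi(t_3)}{2t_3}.
\]
Taking $t_3=M^{\max}(u,v)$ shows that $\Phi$ preserves polarization. So every $\bar X_i$ is polarized, and $\bar W=(\bar X_i\bar X_i^\top)^4$ is polarized with sign $+1$.
\end{proof}

Next we show that the observed run follows the twin run.

\begin{lemma}[Sampling Lemma]\label{lem:sample}
Let $\mathcal F$ be a fixed family of polynomially many functions $g:\Omega\to[-1,1]$. With probability at least $1-n^{O(1)}e^{-\kappa^{1/4}}$, the following hold for all observed points $u,v$ and all $g\in\mathcal F$:
\begin{enumerate}
\item[(i)] $\big|\sum_{w\in V}Z(u,w)g(w)-\sum_{w\in\Omega}\bar Z(u,w)\bar\pi(w)g(w)\big|\le\kappa^{-1/5}$.
\item[(ii)] $|W(u,v)-\bar W(u,v)|\le\theta\kappa^{-1/5}$.
\item[(iii)] $Z(u,v)\lesssim\bar Z(u,v)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Unrolling \textsc{Spread}, we can write each kernel as a sum over walks of bounded length. The weight of a walk is a product of two kinds of \emph{factors}. There is one arc weight, possibly transposed, for each step. There are also some damping values $\varphi(\cdot)\le1$, each evaluated at two vertices of the walk.

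\emph{Step 1: sums with the twin factors.}
We consider two types of sums.
\begin{itemize}
\item In type I, one end of the walk is a given point of $\Omega$. All other vertices are summed, and the last is weighted by a fixed function with values in $[-1,1]$. Put $s=1$.
\item In type II, both ends are given, and the kernel is $\bar W$ or $\bar P_j\bar Z$. Put $s=\theta$.
\end{itemize}
We claim that summing over the observed points with unit weights, in place of summing over $\Omega$ with weights $\bar\pi$, changes the value by $\lesssim s\kappa^{-1/3}$, except with probability $e^{-\kappa^{1/4}}$.

Give unit weight to every point of $\Omega$. Since $\bar\pi\gtrsim1$, the arc weights still have row and column sums $\lesssim1$, and their entries are at most $1/\kappa$. We first check three estimates.
\begin{enumerate}
\item[(a)] The total weight of all walks is $\lesssim s$.
\item[(b)] For each $z\in V$, the walks with a summed vertex over $z$ have weight $\lesssim s/\kappa$.
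\item[(c)] The walks with two summed vertices over the same element of $V$ have weight $\lesssim s/\kappa$.
\end{enumerate}
For type I, drop the damping factors and choose the vertices in order from the given end. Each choice contributes a factor $\lesssim1$. A choice that is restricted to the eight points over a known element of $V$ contributes at most $8/\kappa$. This proves the three estimates.

For type II, fix the one or two positions involved. The walk contains at least four segments with disjoint interiors, each of which is a walk of $\bar X_i$ or of $\bar X_i^\top$. One of these segments has neither position in its interior. Summing over that interior gives a factor $\lesssim\theta$, by flatness. What remains is a walk from the first end and a walk from the second end. We choose their vertices in that order and argue as for type I.

If the summed vertices of a walk lie over distinct elements of $V$, then the probability that all of them are observed is the product of their weights $\bar\pi$. By (c), the mean of the observed sum therefore differs from the twin value by $\lesssim s/\kappa$. Changing the label of $z$ changes the observed sum by at most the weight $\Delta_z$ of the walks with a summed vertex over $z$. By (a) and (b), $\sum_z\Delta_z\lesssim s$ and $\max_z\Delta_z\lesssim s/\kappa$. Thus $\sum_z\Delta_z^2\lesssim s^2/\kappa$, and Lemma~\ref{lem:mcd} proves the claim.

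Assume from now on that the claim holds for all the polynomially many sums in (i), in (ii), and in the twin run.

\emph{Step 2: comparing the factors.}
We show, in the order of computation, that each observed factor equals its twin counterpart up to relative error $\lesssim\kappa^{-1/4}$. Suppose this is true for all earlier factors. Then it is true for the weight of each walk, since a walk has boundedly many factors.

A new factor depends on sums only through the quantities
\[
\max\{P_j(u,V),1/\beta\},\qquad\max\{P_j(V,v),1/\beta\},\qquad\tau/\beta+f_j(u,v),\qquad\max\{M(u,v),\theta/\Lambda\},
\]
where $M$ is $W$ or $P_jZ$. The first three involve sums of type I. In the case of $f_j$, the walk starts at $v$ and the fixed function is $\varphi((\bar P_j\bar Z)(u,\cdot))$. The fourth involves a sum of type II.

By \eqref{eq:params}, each of the four quantities is at least $s/\Lambda$. The additive error from Step 1 therefore contributes a relative error $\lesssim\Lambda\kappa^{-1/3}\le\kappa^{-1/4}$. This completes the induction.

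Items (i) and (ii) follow by combining the two steps. Item (iii) follows from Step 2 and $\bar\pi\gtrsim1$.
\end{proof}

\section{Application to \textsc{clique}}\label{sec:clique}

We now state Theorem~\ref{thm:main} in full.

\begin{theorem}\label{thm:main-formal}
There are an absolute constant $C_0$ and a randomized algorithm $\mathcal A$ with the following guarantee. For every $\delta\in(0,1)$ there is an $\varepsilon>0$ such that, for all sufficiently large $n$, all $c\ge n^{-\varepsilon}$ and all $n$-vertex graphs $G$, on input $\delta$ and $\hat G\sim\cG(G,K_{cn})$ the algorithm returns a clique of size at least $n^{1-\delta}$ with probability at least $1-\exp(-n^{\delta/20})$. Its running time is $O_\delta(n^{C_0})$.
\end{theorem}

To obtain Theorem~\ref{thm:main}, run $\mathcal A$ for $\delta=\frac12,\frac13,\dots,\frac1n$, abort each run after $n^{C_0+1}$ steps, and keep the largest clique.

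Suppose first that \textsc{Spread} does not stop early. For a center $o$, put
\[
\mu=Z(o,\cdot),\qquad\ip{f,g}_\mu=\sum_w\mu(w)f(w)g(w),\qquad U_o=(R_o\cap S_o)\setminus(K'\cup K'').
\]
For $u,v\in V$, let $\mathrm{LP}(o,u,v)$ be the following program in $y\in[0,1]^V$:
\begin{align*}
\text{maximize }&\ \ip{W(v,\cdot),y}_\mu\\
\text{subject to }&\ y_w+y_{w'}\le1&&\text{for }ww'\in E(\hat F),\\
&\ |\ip{W(w,\cdot),y-x''}_\mu|\le2\theta\kappa^{-1/5}&&\text{for }w\in N_{\hat F}(u)\cap(K'\setminus K'').
\end{align*}
The \emph{candidates} for $o$ are of two kinds.
\begin{enumerate}
\item Greedily color, in $\hat F$, those vertices of $U_o$ that have fewer than $\kappa$ neighbors in $U_o$. Each color class is a candidate.
\item For each feasible $\mathrm{LP}(o,u,v)$, take an optimal solution $y$. The set $\{w\in U_o:y_w>1/2\}$ is a candidate.
\end{enumerate}
All candidates are independent in $\hat F$. Let $I_o$ be a candidate of largest measure $\mu$, or the empty set if there is none.

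Call $o$ \emph{good} if $\xi_o=000$, $Z(o,V)\ge\sigma^5$, and $Z(o,V\setminus(R_o\cap S_o))\le\sigma^7$.

\begin{lemma}[Decoding Lemma]\label{lem:decode}
With probability at least $1-n^{O(1)}e^{-\kappa^{1/4}}$, unless \textsc{Spread} stops early, there are at least $\sigma^5n$ good centers, and each of them has $Z(o,I_o)\ge2\sigma^7/\kappa$.
\end{lemma}

\begin{proof}
We apply Lemma~\ref{lem:sample} to polynomially many fixed functions, which appear below.

\emph{Counting good centers.}
We have $\sum_oZ(o,V)\ge\sigma^4n$. By Lemma~\ref{lem:sample}(i) and tameness, $\sum_{o\in V}\bar Z((o,000),\Omega)\gtrsim\sigma^4n$. Hoeffding's inequality and Lemma~\ref{lem:sample}(i) then give $\sum_{o\in V_{000}}Z(o,V)\gtrsim\sigma^4n$, so this sum is at least $3\sigma^5n$. Thus at least $2\sigma^5n$ centers in $V_{000}$ have $Z(o,V)\ge\sigma^5$. By Lemma~\ref{lem:closure}(ii), at least $\sigma^5n$ of them are good.

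\emph{Fixed versions of the sets.}
For each $o\in V$, define the measure $\bar\mu(w)=\bar Z((o,000),w)\bar\pi(w)$ on $\Omega$, and the sets
\[
\bar C_v=\{w\in V:\bar W^{\max}(v,w)\ge\theta/(2\Lambda)\},\qquad
\bar S=\{v\in V:\bar\mu(\bar C_v\times\{0,1\}^3)\ge\sigma^5/3\}.
\]
These objects are fixed. Now let $o$ be good. Lemma~\ref{lem:sample} gives $C_v\subseteq\bar C_v$ and then $S_o\subseteq\bar S$. By tameness of $\bar Z$, restricting to a single label loses only a factor $\lesssim1$ in $\bar\mu$. Lemma~\ref{lem:sample}(i) therefore also gives
\begin{equation}\label{eq:plenty}
\mu(V_{000})\ge3\sigma^6,\qquad\mu(\bar C_v\cap V_{100})\ge3\sigma^6\quad\text{for all }v\in\bar S.
\end{equation}
Let $Q$ be the fixed set of vertices that have at least $\kappa$ neighbors in $\bar S$ in the graph $F$.

\emph{Case 1: $|Q|<\sqrt\kappa$.}
Then $\mu(Q)\le\theta|Q|\le\kappa^{-1/2}$. The greedy coloring covers $U_o\setminus Q$, whose measure is at least $3\sigma^6-\sigma^7-\kappa^{-1/2}\ge\sigma^6$. It uses at most $2\kappa$ colors. So some class has measure at least $\sigma^6/(2\kappa)\ge2\sigma^7/\kappa$.

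\emph{Case 2: $|Q|\ge\sqrt\kappa$.}
Except with probability $(1-c)^{\sqrt\kappa}$, there is a vertex $u\in Q\cap K$. For $w\in\Omega$, let $a_w=\bar W(w,\cdot)/\theta$, a function with values in $[0,1]$.

The vertices $w$ in the last constraint of $\mathrm{LP}(o,u,\cdot)$ are neighbors of $u$ in $\hat F$, so they lie outside $K$ and have label $010$. Swapping the first and third coordinates fixes both $(w,010)$ and $(o,000)$. Viewing $x$ and $x''$ as coordinate functions on $\Omega$, we get $\ip{a_{(w,010)},x-x''}_{\bar\mu}=0$. By Lemma~\ref{lem:sample}(i) and (ii), the vector $x$ is feasible.

Let $T=N_F(u)\cap\bar S$, and put $b_w=a_{(w,010)}\in L^2(\bar\mu)$ for $w\in T$. Define $U:L^2(\bar\pi)\to L^2(\bar\mu)$ and $h_w\in L^2(\bar\pi)$ by
\[
(Ug)(z)=\theta^{-1/2}\sum_{z'}\bar Z(z,z')\bar\pi(z')g(z'),\qquad h_w=\theta^{-1/2}\bar Z((w,010),\cdot).
\]
Then $b_w=Uh_w$. Flatness gives $\sum_{z'}\bar Z(z,z')^2\bar\pi(z')\le\theta$ for each $z$, and $\bar\mu(\Omega)\le1$. Hence $\|h_w\|\le1$ and $\|U\|_F\le1$.

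Apply Lemma~\ref{lem:extra} with $\zeta=\kappa^{-1/3}$, $q=1/2$, $\rho=\nu(010)$ and $T'=T\cap V_{010}$, taking a union bound over all $o$ and all $u\in Q$. The fixed set $T\setminus T_0$ has at least $\kappa/2$ elements. So, with the required probability, it contains a vertex $v$ with label $100$.

Let $y$ be the optimal solution of $\mathrm{LP}(o,u,v)$, and let $e=y-x$. Every $w\in T'$ is adjacent to $u$ in $\hat F$ and so gives a constraint. Feasibility of $x$ and $y$, optimality of $y$, and Lemma~\ref{lem:sample}(ii) yield
\[
\ip{a_{(v,100)},e}_\mu\ge-\kappa^{-1/5},\qquad|\ip{b_w,e}_\mu|\le5\kappa^{-1/5}\quad\text{for }w\in T'.
\]
Define $\tilde e=e\mu/\bar\mu$ on the observed points with $\bar\mu>0$, and $\tilde e=0$ elsewhere in $\Omega$. By Lemma~\ref{lem:sample}(iii), we have $\ip{f,e}_\mu=\ip{f,\tilde e}_{\bar\mu}$ for every $f$, and $\|\tilde e\|_{\bar\mu}\lesssim1$. Lemma~\ref{lem:extra} now controls the unobserved twin $(v,010)$:
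\[
|\ip{a_{(v,010)},e}_\mu|\lesssim\kappa^{-1/12}=\Lambda^{-2}.
\]
Subtracting, we obtain
\begin{equation}\label{eq:twins}
\sum_{w\in V}\mu(w)\big(a_{(v,100)}(w)-a_{(v,010)}(w)\big)(x_w-y_w)\lesssim\Lambda^{-2}.
\end{equation}
By invariance, the difference in large parentheses equals $(x_w-x'_w)\,\bar W^\Delta_{0t}(v,w)/\theta$, where $t=x''_w$. By Lemma~\ref{lem:sign} and $0\le y_w\le1$, every term of \eqref{eq:twins} is nonnegative.

If $w\in\bar C_v\cap V_{100}$ and $y_w\le1/2$, the same lemma shows that the term of $w$ is $\gtrsim\mu(w)/\Lambda$. These vertices therefore have total measure $\lesssim1/\Lambda$, which is at most $\sigma^7$ by \eqref{eq:params}. By \eqref{eq:plenty} and goodness of $o$, the candidate obtained from $y$ has measure at least $3\sigma^6-2\sigma^7\ge2\sigma^7/\kappa$.
\end{proof}

\begin{algorithm}[h]
\caption{\textsc{TwinCliqueFinder}$(\hat G,\delta)$}\label{alg:main}
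\begin{algorithmic}[1]
\State sample $K',K''$ and run \textsc{Spread} on the observed graph
\If{it stops early} \Return a maximal independent set of $\hat F-(B\cup K'\cup K'')$ \EndIf
\State compute $I_o$ for every $o\in V$, and set $I\gets\emptyset$, $D\gets\emptyset$
\While{some $o$ has $Z(o,I_o\setminus D)\ge\sigma^7/\kappa$}
\State $I\gets I\cup(I_o\setminus D)$
\State $D\gets D\cup(N[R_o]\setminus B)$ \Comment{neighborhood in the observed graph}
\EndWhile
\State \Return $I$
\end{algorithmic}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:main-formal}]
We analyze Algorithm~\ref{alg:main}. Outside $K'\cup K''$, the observed graph and $\hat F$ coincide.

Suppose that \textsc{Spread} stops early. By Lemma~\ref{lem:fill}, $|B|\le2n/\beta$, and each vertex outside $B$ has at most $\kappa\beta$ observed neighbors outside $B$. Since $(1-c)^2\ge1/9$, at least $n/10$ vertices avoid $K'\cup K''$, except with probability $e^{-\Omega(n)}$. The output then has size at least $n/(20(\kappa\beta+1))\ge n^{1-\delta}$.

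Suppose that it does not stop early. Each $I_o$ is independent in $\hat F$ and avoids $B\cup K'\cup K''$. Once part of $I_o$ is selected, $I_o$ and all its neighbors outside $B$ lie in $D$. Thus $I$ is independent in $\hat F$, which means that it is a clique of $\hat G$.

Each iteration adds at least $\sigma^7/(\kappa\theta)$ vertices to $I$, by flatness. It adds at most $3\kappa\Lambda^3/\theta$ vertices to $D$, by Lemma~\ref{lem:closure}(i). When the loop ends, Lemma~\ref{lem:decode} shows that every good center has $Z(o,D)\ge\sigma^7/\kappa$. Hence $|D|\ge\sum_oZ(o,D)\ge\sigma^{12}n/\kappa$, and
\[
|I|\ge\frac{\sigma^7}{3\kappa^2\Lambda^3}\,|D|\ge\frac{\sigma^{19}n}{3\kappa^3\Lambda^3}\ge\frac n{3\kappa^3\Lambda^4}\ge\frac n{\kappa^4}=n^{1-\delta}.
\]
The failure probability, including the conditioning on $|K|$, is at most $n^{O(1)}\exp(-n^{\delta/16})$. For each value of $c$, the algorithm performs $O_\delta(1)$ matrix multiplications and solves $n^3$ linear programs with $n$ variables and $O_\delta(\log n)$-bit coefficients. This gives the stated running time.
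\end{proof}

\section{Application to hosts of bounded degree}

Under a degree bound, no reweighting or additional planting is needed. The following is the formal version of Theorem~\ref{thm:dense}.

\begin{theorem}\label{thm:dense-formal}
There is a deterministic algorithm that, given $\hat G$ and an integer $t\ge1$, outputs a list of cliques in time $n^{2t+O(1)}$. Let $G$ have maximum degree $(1-p)n$, let $c\le2/3$ and $cp\ge n^{-1/80}$, and let $n$ be sufficiently large. With probability at least $1-\exp(-n^{1/5})$ over $\hat G\sim\cG(G,K_{cn})$:
\begin{enumerate}
\item[(i)] for $t=1$, the list contains a clique of size at least $cpn/6$;
\item[(ii)] for $t=\lceil\frac9p\ln\frac{100}p\rceil$, the list contains $K$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\zeta=n^{-1/3}$ and $\ip{f,g}=\frac1n\sum_wf(w)g(w)$. Put
\[
a_v(w)=\frac{|N_F(v)\cap N_F(w)|}n,\qquad\hat a_v(w)=\frac{|N_{\hat F}(v)\cap N_{\hat F}(w)|}n.
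\]

\emph{Algorithm.}
For each sequence of pairs $(u_1,v_1),\dots,(u_t,v_t)$, maximize $\sum_i\ip{\hat a_{v_i},y}$ over $y\in[0,1]^V$, subject to $y_w+y_{w'}\le1$ for $ww'\in E(\hat F)$ and
\[
\Big|\Big\langle\hat a_w,\ y-\frac c{1+c}\Big\rangle\Big|\le2\zeta\qquad\text{for all }w\in\bigcup_iN_{\hat F}(u_i).
\]
If the program is feasible, list the independent set $I=\{w:y_w>1/2\}$. Also list $V\setminus N_{\hat F}(I)$ if it is independent.

\emph{Feasibility.}
By Hoeffding's inequality, we may assume that all $v,w$ satisfy
\begin{equation}\label{eq:codeg}
\big|\hat a_v(w)-(1-c\max\{x_v,x_w\})\,a_v(w)\big|\le\zeta,\qquad|\ip{a_v,x-c}|\le\zeta.
\end{equation}
Pointwise, $(1-cx)(x-\frac c{1+c})=\frac{x-c}{1+c}$. If all $u_i$ lie in $K$, their neighbors in $\hat F$ lie outside $K$, and so $x$ is feasible.

\emph{Choosing the pairs.}
The graph $F$ has minimum degree $pn-1\ge pn/2$. If $A$ is its adjacency matrix, then $a_v=(A/n)\mathbf 1_{N_F(v)}$ and $\|A/n\|_F\le1$. For each $u$, apply Lemma~\ref{lem:extra} to the vectors $a_w$ with
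\[
T=N_F(u),\qquad T'=T\setminus K,\qquad\rho=1-c,\qquad q=p^2/32.
\]
Let $T_0(u)$ be the exceptional set. Call $v$ \emph{reliable} if $v\notin T_0(u)$ for at least half of its neighbors $u$ in $F$. At most $qn^2/(pn/4)=pn/8$ vertices are unreliable.

Say that $v$ \emph{covers} $w$ if $a_v(w)\ge p^2/8$. This relation is symmetric. If $w$ has degree $d$ in $F$, then $a_v(w)\le d/n$ for every $v$, and $\sum_va_v(w)\ge pd/2$. So at least $pn/4$ vertices $v$ have $a_v(w)\ge pd/(4n)\ge p^2/8$. In particular, each $w$ is covered by at least $pn/8$ reliable vertices.

All these sets are determined by $F$ and $c$. By Chernoff's bound, we may assume the following.
\begin{itemize}
\item Each reliable $v$ has a neighbor $u\in K$ in $F$ with $v\notin T_0(u)$.
\item Each vertex covers at least $cpn/5$ vertices of $K$.
\item Each vertex is covered by at least $cpn/9$ reliable vertices of $K$.
\item Each vertex has at least $cpn/3$ neighbors in $K$ in the graph $F$.
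\end{itemize}
Take any reliable $v_1,\dots,v_t\in K$, and pair each $v_i$ with such a neighbor $u_i\in K$.

\emph{Decoding.}
Let $y$ be optimal, and put $e=y-x$ and $\tilde e=(1-cx)e$. By the constraints and \eqref{eq:codeg}, $|\ip{a_w,\tilde e}|\le5\zeta$ for all $w\in N_F(u_i)\setminus K$. Lemma~\ref{lem:extra} then gives $|\ip{a_{v_i},\tilde e}|\le8\zeta^{1/4}/p$.

We have $e\le0$ on $K$ and $e\ge0$ outside $K$. Since $c\le2/3$, it follows that
\[
(1-c)e\le\Big(1-\frac c2\Big)\tilde e-\frac c6|e|
\]
pointwise. Optimality and \eqref{eq:codeg} give $0\le\sum_i\big((1-c)\ip{a_{v_i},e}+\zeta\big)$, and therefore
\[
\sum_i\ip{a_{v_i},|e|}\le\frac{54\,t\,\zeta^{1/4}}{cp}.
\]
Each vertex of $K\setminus I$ that is covered by some $v_i$ contributes at least $p^2/(16n)$ to the left side. In both parts of the theorem $t=O(p^{-2})$. So the number of these vertices is $O(n^{11/12}/(cp^5))$, which is at most $cpn/100$ because $c^2p^6\ge n^{-6/80}$.

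For $t=1$, this gives $|I|\ge cpn/5-cpn/100\ge cpn/6$, proving (i).

For (ii), a uniformly random vertex of $K$ is reliable and covers a given $w$ with probability at least $p/9$. Hence some choice of reliable $v_1,\dots,v_t\in K$ leaves at most $(1-p/9)^tcn\le cpn/100$ vertices of $K$ uncovered. For this choice, $|K\setminus I|\le cpn/50$. Every vertex outside $K$ then has a neighbor in $I\cap K$ in the graph $\hat F$. Since $I$ is independent, $I\subseteq K$, and so $V\setminus N_{\hat F}(I)=K$.

We used polynomially many events, each of which fails with probability at most $\exp(-n^{1/4})$. This proves the probability bound.
\end{proof}

\appendix
\section{Concentration inequalities}

\begin{lemma}[Bounded differences \cite{McD}]\label{lem:mcd}
Let $Y$ be a real function of independent random variables, and suppose that changing the $i$-th variable changes $Y$ by at most $\Delta_i$. For every $s>0$, each of the events $Y\ge\mathbb EY+s$ and $Y\le\mathbb EY-s$ has probability at most $\exp(-2s^2/\sum_i\Delta_i^2)$.
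\end{lemma}

Hoeffding's inequality is the special case in which $Y$ is a sum. We also use Chernoff's bound: if $Y$ is a sum of independent Bernoulli variables and $\eta\in(0,1)$, then $\Pr[Y\le(1-\eta)\mathbb EY]\le\exp(-\eta^2\,\mathbb EY/2)$.

\end{document}
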